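\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\let\eps=\varepsilon
\let\vph=\varphi
\DeclareMathOperator\dvg{div}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\cof{cof}
\DeclareMathOperator\dist{dist}
\newcommand\R{\mathbb{R}}
\newcommand\D{\mathbb{D}}
\newcommand\T{\mathbb{T}}
\newcommand\A{\mathbb{A}}
\newcommand\cO{\mathcal{O}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cH{\mathcal{H}}
\newcommand\cL{\mathcal{L}}
\newcommand\cX{\mathcal{X}}
\newcommand\cU{\mathcal{U}}
\newcommand\dpt{\partial_t}

\begin{document}

\title[Instantaneous loss of density bounds]{Instantaneous Loss of Density Bounds for Compressible Fluids with Variable Shear Viscosity}
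\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the barotropic Navier--Stokes equations in $\R^2$ and $\R^3$, for one fluid or for a mixture of two. When the shear viscosity is constant, Hoff's theory shows that a density starting close to a constant stays close to it, however rough it is. We prove that this fails for every non-constant shear viscosity. The failure is complete if the viscosity increases with the density, or depends monotonically on the volume fraction alone. Smooth data at rest and arbitrarily close to a constant then produce any prescribed density in an arbitrarily short time. For generic continuous data, no finite-energy weak solution has a density bounded above and below on any time interval. For non-degenerate laws, the density of every such solution has essential supremum $+\infty$ and essential infimum $0$ in every ball, on every initial time interval. The data can also be taken small in the critical space $B^{d/2}_{2,m}$ for any $m>1$, and this range is optimal.
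\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
We study the following system in $\R^d$, $d\in\{2,3\}$:
\begin{equation}\label{sys}
\begin{cases}
\dpt c+u\cdot\nabla c=0,\\
\dpt\rho+\dvg(\rho u)=0,\\
\dpt(\rho u)+\dvg(\rho u\otimes u)+\nabla P(\rho,c)=\dvg\big(2\mu(\rho,c)\D u\big)+\nabla\big(\lambda(\rho,c)\dvg u\big).
\end{cases}
\end{equation}
Here $\rho$ is the density, $u$ the velocity, $\D u$ its symmetric gradient, and $c$ the volume fraction of one of two constituents. For constant $c$ we recover the barotropic Navier--Stokes equations with density-dependent viscosity.

A basic question is whether a density that is initially bounded above and below remains so, at least for small data and short times. When $\mu$ is constant, the effective flux $(2\mu+\lambda)\dvg u-P$ solves a Poisson equation whose source is the divergence of the inertial force. This is the origin of Hoff's density bounds \cite{Hoff1,Hoff2}. When $\mu$ varies, the flux contains in addition a commutator of $\mu$ with Riesz transforms, applied to $\D u$. Zodji \cite{Z2,Z3} controls this term for piecewise H\"older densities. He points out that there is no known way to propagate a mere $L^\infty$ bound, and suggests that Hoff's argument does not extend.

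We show that the obstruction lies in the equations themselves: there is no such bound. The results are stated in Section \ref{main} and compared with earlier work in Section \ref{review}.

\subsection{Main results}\label{main}
We write $z=(\rho,c)\in\cO:=(0,\infty)\times\cC$, where $\cC$ is an open interval, and we fix a state $\widetilde z=(\widetilde\rho,\widetilde c)\in\cO$ at infinity. We set
\[
\nu=2\mu+\lambda,\qquad k=\mu+\lambda,\qquad \widetilde P=P(\widetilde z),\qquad H(\rho,c)=\rho\int_{\widetilde\rho}^{\rho}\frac{P(s,c)-\widetilde P}{s^2}\,ds .
\]

\medskip\noindent\textbf{Assumptions on the pressure and viscosity laws.}
Throughout, $P,\mu,\lambda$ are smooth on $\cO$ and
\[
\partial_\rho P>0,\qquad \mu>0,\qquad \mu+\lambda>0,\qquad 2\mu+d\lambda\geqslant0 .
\]
The strongest conclusions are obtained in either of the following cases:
\begin{itemize}
\item[(A)] $\partial_\rho\mu>0$ on $\cO$;
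\item[(B)] $\mu=\mu(c)$, and $\mu'\neq0$ on $\cC$.
\end{itemize}
Case (A) includes all the laws $\mu=\mu_0+\rho^\delta$ with $\mu_0\geqslant0$ and $\delta>0$, and thus the shallow water system. Case (B) describes a mixture of two Newtonian fluids with different viscosities. To treat solutions that may contain vacuum or have unbounded density, we use a further condition:
\begin{itemize}
\item[(G)] the laws extend continuously to $\rho=0$, $P(0,c)=0$, and, locally uniformly in $c$,
\[
\mu\geqslant \mu_0>0,\qquad \mu+|\lambda|+P\leqslant C(1+\rho+|H|).
\]
\end{itemize}
For example, (G) holds for $P=\rho^\gamma$, $\mu=1+\rho^\delta$ and $\lambda=0$, with $\gamma\geqslant1$ and $0<\delta\leqslant\gamma$.

\medskip\noindent\textbf{Assumptions on the initial data.}
Fix $m\in(1,\infty)$, and let $\cX$ be the closure of $C_c^\infty(\R^d;\R^2)$ for the norm
\[
\|\Phi\|_{\cX}=\|\Phi\|_{L^1}+\|\Phi\|_{L^\infty}+\|\Phi\|_{B^{d/2}_{2,m}} .
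\]
Its elements are continuous and vanish at infinity. The data $z_0=(\rho_0,c_0)$ range over the open set
\[
\cU=\{z_0\in\widetilde z+\cX:\ z_0(\R^d)\subset\cO\}.
\]
The initial velocity $u_0\in H^\infty=\bigcap_sH^s(\R^d)$ is fixed, and we assume that
\begin{equation}\label{nondeg}
\text{every ball contains a point where $\D u_0$ is not a nonzero multiple of the identity.}
\end{equation}
This holds for $u_0=0$, and more generally whenever $\dvg u_0=0$.

We call a solution \emph{smooth} on $[0,T]$ if $z-\widetilde z$ and $u$ belong to $C^\infty([0,T];H^\infty)$ and $z$ stays in a compact subset of $\cO$. Smooth data are defined in the same way. By the classical theory \cite{VH,Ka}, smooth data generate a unique local smooth solution. It can be continued as long as $(z-\widetilde z,u)$ is bounded in $H^3$ and $z$ stays in a compact subset of $\cO$.

\begin{definition}\label{weak}
Let $\mathbb S(z,\nabla u)=2\mu\D u+\lambda(\dvg u) I$. A \emph{weak solution} on $(0,T)$ is a triple $(\rho,c,u)$, with $\rho\geqslant0$ and $c$ valued in a compact subset of $\cC$, such that:
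\begin{itemize}
\item $u\in L^2(0,T;H^1)$, $\mathbb S:\nabla u\in L^1((0,T)\times\R^d)$, and
\[
\rho|u|^2+\min\{|\rho-\widetilde\rho|,|\rho-\widetilde\rho|^2\}+|H|+\rho|c-\widetilde c|^2\in L^\infty(0,T;L^1);
\]
\item the momentum equation and the equations $\dpt(\rho c^j)+\dvg(\rho c^ju)=0$, $j=0,1,2$, hold in the sense of distributions, with their initial data;
\item for almost every $t$,
\[
\int_{\R^d}\Big(\tfrac12\rho|u|^2+H\Big)(t)+\int_0^t\!\!\int_{\R^d}\mathbb S:\nabla u\leqslant\int_{\R^d}\Big(\tfrac12\rho_0|u_0|^2+H(z_0)\Big).
\]
\end{itemize}
\end{definition}

\begin{theorem}\label{th1}
Assume {\rm(A)} or {\rm(B)}, and let $u_0$ satisfy \eqref{nondeg}. There is a dense $G_\delta$ subset of $\cU$ such that, for every $z_0$ in this subset and every $T>0$, the following hold.
\begin{enumerate}
\item There is no weak solution on $(0,T)$ with data $(z_0,u_0)$ such that $\rho$ and $1/\rho$ are bounded.
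\item If {\rm(G)} holds, then for every weak solution on $(0,T)$ with these data, every ball $B$ and every nonempty open interval $I\subset(0,\infty)$, the set $\{(t,x)\in(0,T)\times B:\rho(t,x)\in I\}$ has positive measure. In particular,
\[
\operatorname*{ess\,sup}_{(0,T)\times B}\rho=+\infty,\qquad \operatorname*{ess\,inf}_{(0,T)\times B}\rho=0 .
\]
\end{enumerate}
In case {\rm(A)} the same is true in $\{z_0\in\cU:c_0\equiv\widetilde c\}$, that is, for a single fluid.
\end{theorem}

Theorem \ref{th1} is a consequence of the following statement on smooth solutions.

\begin{theorem}\label{th2}
Assume {\rm(A)} or {\rm(B)}. Let $(z_0,u_0)$ be smooth data satisfying \eqref{nondeg}. Let $B$ be a ball, $I\subset(0,\infty)$ a nonempty open interval, and $T,\eps>0$. Then there are $\tau\in(0,T)$ and $\Phi\in C^\infty_c(B;\R^2)$, with $\|\Phi\|_\cX\leqslant\eps$, such that the solution with data $(z_0+\Phi,u_0)$ is smooth on $[0,\tau]$ and
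\[
\rho(\tau,x)\in I\quad\text{for some }x\in B .
\]
In case {\rm(A)}, only $\rho_0$ is perturbed.
\end{theorem}

Our last result needs no monotonicity. It applies to every non-constant shear viscosity, at a suitable equilibrium.

\begin{theorem}\label{th3}
Assume only that $\nabla\mu(\widetilde z)\neq0$. There is $\delta_0>0$ with the following property. For all $T,\eps>0$ there are $\tau\in(0,T)$ and $\Phi\in C_c^\infty$, with $\|\Phi\|_\cX\leqslant\eps$, such that the solution with data $(\widetilde z+\Phi,0)$ is smooth on $[0,\tau]$ and $\|\rho(\tau)-\widetilde\rho\|_{L^\infty}\geqslant\delta_0$. If $\partial_\rho\mu(\widetilde z)\ne0$, only the density is perturbed.
\end{theorem}

\begin{remark}
The case $m=2$ gives data in $H^{d/2}\cap L^\infty$. The condition $m>1$ is optimal. Indeed, for $m=1$ the one-fluid system has local solutions with density bounded above and below, also when the viscosity is variable \cite{CMZ1,Da}. Theorem \ref{th1} also shows that the H\"older hypothesis of \cite{Z2,Z3} cannot be relaxed to continuity, even in the absence of an interface.
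\end{remark}

\begin{remark}
We follow one particle and record the velocity gradient that it experiences over a whole time interval. A small bump placed in the initial data around this particle, at a very small scale, changes this record by a superposition of \emph{laminates}, which are plane-wave solutions of the linearized balance of forces. Nesting many bumps gives a control system on the space of records. We steer this system in three stages.
\begin{itemize}
\item Four laminates, whose initial amplitudes cancel, multiply the strain rate by a fixed factor. Iterating, we obtain a strain of size independent of the length of the time interval, and the pressure becomes negligible.
\item This strain is still small, and the main difficulty is to enlarge it in the nonlinear regime. We continue the laminates analytically to complex directions, where they have a singularity. Placing the singularity just beyond the final time stretches the fluid while hardly changing its density.
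\item Under a large strain, a layer that is slightly more viscous than its surroundings can be compressed without limit, and a less viscous one can be rarefied without limit.
\end{itemize}
\end{remark}

\begin{remark}
We do not claim that weak solutions exist in Theorem \ref{th1}(2), nor that the vacuum set has positive measure. The solutions of Theorem \ref{th2} do not blow up on $[0,\tau]$. For laws outside (A) and (B) we prove only Theorem \ref{th3}. In case (B) the volume fraction is continuous, so a sharp interface between two fluids of constant viscosities is not covered.
\end{remark}

\subsection{Review of known results}\label{review}
For constant viscosities, Hoff \cite{Hoff1,Hoff2} constructed global solutions of small energy whose density is merely bounded, and stays bounded above and below. Huang, Li and Xin \cite{HLX} obtained classical solutions with small energy and large oscillations. T.~Zhang \cite{Zh} allowed $\lambda$ to depend on the density, with $\mu$ still constant. Density jumps across interfaces were studied in \cite{Hoff3,DFP}, and recently for heat-conducting fluids in \cite{FM}. Vasseur and Zatorska \cite{VZ} proved the stability in the energy norm of measurable two-fluid equilibria, again with constant viscosities.

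For variable $\mu$, the existing density bounds require some regularity of the data: critical Besov regularity in \cite{CMZ1,Da}, and piecewise H\"older regularity in \cite{Z1,Z2,Z3}. The weak solutions based on the Bresch--Desjardins entropy \cite{BD,VY,BVY} come with no pointwise density bound. A related difficulty arises for anisotropic viscosity, for which Bresch and Burtea \cite{BB} developed a version of Hoff's theory without the $L^\infty$ bound. The ill-posedness results of \cite{CMZ2} concern Besov norms and constant viscosities. To our knowledge, it was not known whether Hoff's bounds could fail for variable $\mu$.

Several ideas used below come from other settings. Iterated laminates are classical in the theory of composites \cite{Mi}, and Faraco \cite{Fa} used them to produce large gradients for elliptic equations. Sums of bumps at separated scales were used by Bourgain and Li \cite{BL} to create large deformations in the Euler equations. Elgindi and Masmoudi \cite{EM} derived ill-posedness from the unboundedness of singular integrals on $L^\infty$. Constructions in which each layer sees the preceding ones as an affine flow appear in the work of C\'ordoba and Mart\'inez-Zoroa \cite{CM}. Weak and smooth solutions are compared by the relative energy method \cite{FJN}, with an additional conserved term for the volume fraction, as in \cite{VZ} and the references therein.

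\medskip\noindent\textbf{Organization of the paper.}
Section \ref{sec2} introduces the control system and states the key lemmas. These are proved in Section \ref{sec3}, except for the stability estimate, which is proved in Appendix \ref{app}. The theorems are deduced in Section \ref{sec4}.

\section{Statement of the key lemmas}\label{sec2}
\subsection{Histories and laminates}
A \emph{history} is a pair $(z_*,A)$ in $\mathcal M=\cO\times L^2(0,1;\R^{d\times d})$, where $z_*=(\rho_*,c_*)$. With it we associate
\[
D=\tfrac12(A+A^T),\qquad\theta=\tr A,\qquad F'=AF,\quad F(0)=I,\qquad \rho(t)=\frac{\rho_*}{\det F(t)}=\rho_*e^{-\int_0^t\theta}.
\]
Along a history, the laws are evaluated at $(\rho(t),c_*)$.

Consider a smooth solution on $[0,\tau]$, and let $X(t,y)$ be the position at time $\tau t$ of the particle issued from $y$. The \emph{history of the solution at $y_0$} is
\[
\big(z_0(y_0),\ t\mapsto\tau\nabla u(\tau t,X(t,y_0))\big),\qquad\text{where }(\nabla u)_{ij}=\partial_ju^i .
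\]
Its $\rho(1)$ is the density of this particle at time $\tau$. In the rescaled time, the stress becomes
\[
\Pi^\tau(z,A)=2\mu D+(\lambda\theta-\tau P)I .
\]
We also use this expression for $\tau=0$.

Let $\zeta=(\zeta^1,\zeta^2)\in\R^2$ and let $N$ be a unit vector. The \emph{laminate} $V^\tau_{\zeta,N}$ is the vector field on $\mathcal M$ given by
\[
V^\tau_{\zeta,N}(z_*,A)=(\zeta,\,b\otimes n),\qquad n(t)=\frac{F^{-T}N}{|F^{-T}N|},
\]
where $b(t)\in\R^d$ and $\alpha(t)\in\R$ solve
\begin{equation}\label{lam}
\mu b+k(b\cdot n)n+2\dot\mu Dn+(\dot\lambda\theta-\tau\dot P)n=0,\qquad \alpha'=-b\cdot n,\qquad\alpha(0)=\zeta^1/\rho_* .
\end{equation}
Here and below, a dot denotes the variation of a law:
\[
\dot g=\rho\alpha\,\partial_\rho g+\zeta^2\partial_cg .
\]
Thus $\alpha$ is the variation of $\log\rho$, and the first equation in \eqref{lam} says that the variation $\delta\Pi^\tau$ of the stress satisfies $(\delta\Pi^\tau)n=0$.

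Eliminating $b$ leaves a linear scalar differential equation for $\alpha$. Hence $V^\tau_{\zeta,N}$ is linear in $\zeta$, even in $N$, and smooth in $(\tau,N,z_*,A)$. It is also smooth when $L^2(0,1)$ is replaced by $C^0([0,1])$ or $C^1([0,1])$.

A \emph{$\tau$-chain} is a continuous curve $s\mapsto(z^s,A^s)$ in $\mathcal M$ made of finitely many integral curves of finite sums $\sum_jV^\tau_{\zeta_j,N_j}$. Its \emph{amplitude} is $\max_s|z^s-z^0|$. The first lemma says that chains are realized by actual solutions, at a cost given by their amplitude alone.

\begin{lemma}\label{realize}
Consider a smooth solution on $[0,\tau]$ with data $(z_0,u_0)$, and a $\tau$-chain of amplitude at most $\delta$ starting from its history at $y_0$. For every $\eta>0$ there is $\Phi\in C_c^\infty(B(y_0,\eta);\R^2)$ with
\[
\|\Phi\|_{L^\infty}\leqslant\delta+\eta,\qquad\|\Phi\|_{L^1}+\|\Phi\|_{B^{d/2}_{2,m}}\leqslant\eta,
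\]
such that the solution with data $(z_0+\Phi,u_0)$ is smooth on $[0,\tau]$. Its history at $y_0$ is within $\eta$ of the end of the chain, and $X(1,y_0)$ is changed by at most $\eta$. If the chain uses only vectors $\zeta$ with $\zeta^2=0$, then the second component of $\Phi$ vanishes.
\end{lemma}

\subsection{Steering the histories}
Let $\cD$ be the space of continuous paths of the form $A=A_{11}e_1\otimes e_1+A_{22}e_2\otimes e_2$. For any path we set
\[
q=A_{11}-A_{22},\qquad l(t)=\int_0^tq,\qquad\text{and, if }q>0,\quad p=\theta/q .
\]

\begin{lemma}[Amplification]\label{amplify}
Let $(z_0,u_0)$ be smooth data, and let $z_*=z_0(y_0)$. Assume that $\nabla\mu(z_*)\neq0$ and that $\D u_0(y_0)$ is not a nonzero multiple of the identity. After a rotation of the axes, there is $C_0$ such that the following holds for every small $a>0$. There are $\tau_j\to0$ and $\tau_j$-chains of amplitude zero, going from the history at $y_0$ of the solution on $[0,\tau_j]$ to $(z_*,A_j)$, where $A_j$ converges uniformly to a path $A_\infty$ satisfying
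\begin{equation}\label{seed}
A_\infty\in\cD,\qquad |q-a|+|\theta|\leqslant C_0a^2\quad\text{on }[0,1].
\end{equation}
\end{lemma}

\begin{lemma}[Stretching]\label{stretch}
Assume {\rm(A)} or {\rm(B)}, and let $z_*\in\cO$ and $C_0,S,\eps_1>0$. If $a$ is small enough and $A_\infty$ satisfies \eqref{seed}, then a $0$-chain of amplitude zero joins $(z_*,A_\infty)$ to a history $(z_*,A)$ with
\begin{equation}\label{long}
A\in\cD,\qquad q>0,\qquad |p|<\eps_1,\qquad |l(1)-S|<\eps_1 .
\end{equation}
\end{lemma}

\begin{lemma}[Separation]\label{separate}
Assume {\rm(A)} or {\rm(B)}. Let $z_*\in\cO$, $\delta>0$, and let $I\subset(0,\infty)$ be a nonempty open interval. There are $S,\eps_1>0$ such that every history $(z_*,A)$ satisfying \eqref{long} is joined, by a $0$-chain of amplitude at most $\delta$, to a history with $\rho(1)\in I$.
\end{lemma}

When $\partial_\rho\mu(z_*)\neq0$, all these chains use only vectors $\zeta$ with $\zeta^2=0$.

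\subsection{Stability of smooth solutions}
We call $\mathcal Z$ an \emph{admissible range} if it is a compact subset of $\cO$, or if (G) holds and $\mathcal Z=[0,\infty)\times\cC'$ with $\cC'\subset\cC$ compact.

\begin{lemma}\label{stable}
Let $(\bar\rho,\bar c,\bar u)$ be a smooth solution on $[0,\tau]$ with data $(\bar z_0,u_0)$, where $\bar z_0\in\cU$, and let $\mathcal Z$ be an admissible range. There is $C$ such that, for all $z_0$ close enough to $\bar z_0$ in $\cU$, every weak solution on $(0,\tau)$ with data $(z_0,u_0)$ and $z\in\mathcal Z$ almost everywhere satisfies
\[
\operatorname*{ess\,sup}_{(0,\tau)}\int_{\R^d}\min\{1,|\rho-\bar\rho|^2\}\leqslant C\|z_0-\bar z_0\|_{L^2}^2 .
\]
\end{lemma}

\section{Proofs of the key lemmas}\label{sec3}
\subsection{Proof of Lemma \ref{realize}}
The number $\tau$ is fixed in this proof. With $F=\nabla X$, system \eqref{sys} reads
\begin{equation}\label{lagr}
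\tau^{-1}\rho_0\,\dpt^2X=\dvg\T(z_0,F,\dpt F),\qquad
\T(z_0,F,G)=\Pi^\tau\Big(\big(\tfrac{\rho_0}{\det F},c_0\big),GF^{-1}\Big)\cof F .
\end{equation}
The function $\T$ is affine in $G$. We denote its linear part by $\A(z_0,F)G$.

\medskip\noindent\textbf{Step 1: A bump in an affine flow, without inertia.}
Fix an even function $\vph\in C_c^\infty(\R^d;\R^2)$. Let $\mathcal G$ be the closure of $\{\nabla\chi:\chi\in C_c^\infty(\R^d;\R^d)\}$ in $H^3$, and let $\mathbb Q$ be the $L^2$-orthogonal projection onto gradients. Given a history $(z_*,A)$, with deformation $F(t)$, and a small $\eps$, we seek $Z\in H^1(0,1;\mathcal G)$ such that $Z(0)=0$ and
\begin{equation}\label{cell}
\dvg T_0[Z]=0,\qquad T_0[Z]:=\T(z_*+\eps\vph,F+Z,F'+\dpt Z)-\T(z_*,F,F').
\end{equation}
Since $H^3$ is an algebra and $\T$ is affine in $G$, the map $(\eps,z_*,A,Z)\mapsto\mathbb QT_0[Z]\in L^2(0,1;\mathcal G)$ is smooth near $\eps=0$, $Z=0$. It vanishes there, and its differential in $Z$ has the form $\mathbb Q(\A(t)\dpt Z+\mathbb B(t)Z)$ with $\mathbb B\in L^2(0,1)$. We have
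\[
\A(\beta\otimes N):(\beta\otimes N)=\det F\,|F^{-T}N|^2\big(\mu|\beta|^2+k(\beta\cdot n)^2\big),
\]
so the Fourier multiplier $\mathbb Q\A(t)$ is invertible on $\mathcal G$, uniformly in $t$. By the theory of linear differential equations, the differential is an isomorphism. The implicit function theorem gives a solution $Z$ of \eqref{cell} depending smoothly on $(\eps,z_*,A)$. The smallness of $\eps$ and the bounds on $Z$ are uniform near any compact set of histories.

The history at the center of the bump is
\[
\Psi_\eps(z_*,A)=\Big(z_*+\eps\vph(0),\ \big(F'+\dpt Z(\cdot,0)\big)\big(F+Z(\cdot,0)\big)^{-1}\Big).
\]
We compute its derivative at $\eps=0$ by Fourier transform. At frequency $\xi$, with $N=\xi/|\xi|$, the variation of $z_*$ is $\zeta=\widehat\vph(\xi)\in\R^2$. The variation of $F$ has the form $\beta(t)\otimes N$ with $\beta(0)=0$, and the linearized equation is $(\delta\T)N=0$.

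The vector $(\cof F)N$ is parallel to $n$ and is unchanged by such a variation. The equation therefore becomes $(\delta\Pi^\tau)n=0$. Moreover $\delta A=(\beta'-A\beta)\otimes F^{-T}N$ has the form $b\otimes n$, and $\delta\log\rho=\zeta^1/\rho_*-\int_0^tb\cdot n$. This is exactly \eqref{lam}. Hence, uniformly near compact sets,
\begin{equation}\label{expand}
\Psi_\eps=\mathrm{Id}+\eps V_\vph+O(\eps^2),\qquad V_\vph=(2\pi)^{-d}\int_{\R^d}V^\tau_{\widehat\vph(\xi),\,\xi/|\xi|}\,d\xi .
\end{equation}

\medskip\noindent\textbf{Step 2: Inserting the bump in a smooth solution.}
Let $\bar X$ be the flow of any smooth solution on $[0,\tau]$. Let $(\bar z_0,u_0)$ be its data and $(z_*,A)$ its history at $y_0$, and let $\eps$ and $Z$ be as in Step 1. We make the following claim.

\emph{For small $h>0$, the solution with data $(\bar z_0+\eps\vph((\cdot-y_0)/h),u_0)$ is smooth on $[0,\tau]$. As $h\to0$, its history at $y_0$ tends to $\Psi_\eps(z_*,A)$, and $X(1,y_0)\to\bar X(1,y_0)$.}

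On the interval of existence of this solution, write $X(t,y_0+hy)=\bar X(t,y_0+hy)+h\chi(t,y)$. From now on, barred quantities are evaluated at $y_0+hy$. Their derivatives in $y$ are bounded uniformly for $h\leqslant1$. Set $\varrho=(\bar\rho_0+\eps\vph^1)/\tau$ and
\[
T_h[Z]=\T(\bar z_0+\eps\vph,\bar F+Z,\dpt\bar F+\dpt Z)-\T(\bar z_0,\bar F,\dpt\bar F).
\]
Subtracting the two equations \eqref{lagr}, we obtain
\[
h^2\varrho\,\dpt^2\chi+h\tau^{-1}\eps\vph^1\dpt^2\bar X=\dvg T_h[\nabla\chi],\qquad \chi(0)=\dpt\chi(0)=0 .
\]
Given a small $\sigma>0$, choose $\chi_\sigma\in C_c^\infty((0,1]\times\R^d)$ with $\|\nabla\chi_\sigma-Z\|_{H^1(0,1;H^3)}\leqslant\sigma$. By \eqref{cell}, the difference $\psi=\chi-\chi_\sigma$ solves
\begin{equation}\label{psi}
h^2\varrho\,\dpt^2\psi=\dvg\Sigma+f,\qquad\Sigma=T_h[\nabla\chi]-T_h[\nabla\chi_\sigma]+R,\qquad\psi(0)=\dpt\psi(0)=0,
\end{equation}
where
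\[
R=T_h[\nabla\chi_\sigma]-T_0[Z],\qquad f=-h^2\varrho\,\dpt^2\chi_\sigma-h\tau^{-1}\eps\vph^1\dpt^2\bar X .
\]
Below, $C$ is independent of $\sigma$ and $h$, and $o(1)$ refers to $h\to0$ with $\sigma$ fixed. Since $\vph$ and $\chi_\sigma$ have compact support, $T_h[\nabla\chi_\sigma]\to T_0[\nabla\chi_\sigma]$ in $L^2(0,1;H^3)$. Thus $\|R\|_{L^2H^3}\leqslant C\sigma+o(1)$. Also, $f$ is supported in a fixed ball and $\|f\|_{L^\infty H^3}\leqslant C_\sigma h$.

Assume that $\|\nabla\psi\|_{H^3}\leqslant\sigma_0$ on some time interval. If $\sigma_0$, $\sigma$ and $h$ are small, then $F=\bar F+\nabla\chi$ and $F^{-1}$ are uniformly bounded there. With $\A=\A(\bar z_0+\eps\vph,F)$, the product rules in $H^3$ give
\[
\Sigma=\A\nabla\dpt\psi+\Sigma',\qquad\|\Sigma'\|_{H^3}\leqslant Cg(t)\|\nabla\psi\|_{H^3}+\|R\|_{H^3},
\]
where $g=1+\|\nabla\dpt\chi_\sigma\|_{H^3}$ is bounded in $L^2(0,1)$ independently of $\sigma$. The coefficient $\A$ is bounded in $W^{3,\infty}+H^3$. Since $2\mu+d\lambda\geqslant0$, we have for $v\in H^1$
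\begin{equation}\label{korn}
\int\mathbb S(z,\nabla v):\nabla v\geqslant\int2\mu\Big|\D v-\frac{\dvg v}{d}I\Big|^2\geqslant(\inf\mu)\int|\nabla v|^2 .
\end{equation}
Changing variables by the flow, we deduce that $\int\A\nabla v:\nabla v\geqslant C^{-1}\|\nabla v\|_{L^2}^2$.

For $|\gamma|=j\leqslant3$, apply $\varrho\,\partial^\gamma\varrho^{-1}$ to \eqref{psi} and test with $\partial^\gamma\dpt\psi$. When $j\geqslant1$, Sobolev embeddings give
\[
\|[\partial^\gamma,\A]\nabla\dpt\psi\|_{L^2}+\|\partial^\gamma\dpt\psi\|_{L^2}\leqslant C\|\nabla\dpt\psi\|_{H^{j-1}},\qquad
\|[\partial^\gamma,\varrho^{-1}]\dvg\Sigma\|_{L^2}\leqslant C\|\Sigma\|_{H^j}.
\]
When $j=0$ there are no commutators, and the Gagliardo--Nirenberg inequality gives
\[
\Big|\int f\cdot\dpt\psi\Big|\leqslant C_\sigma h\|\dpt\psi\|_{L^3}\leqslant C_\sigma h^{d/6}\big(h\|\dpt\psi\|_{L^2}+\|\nabla\dpt\psi\|_{L^2}\big).
\]
By Young's inequality, the estimate of order $j$ controls $\|\nabla^{j+1}\dpt\psi\|_{L^2}^2$ up to $C\|\nabla\dpt\psi\|^2_{H^{j-1}}$ and the source terms. We add these estimates with weights decreasing in $j$. The quantity
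\[
E(t)=h^2\|\dpt\psi(t)\|_{H^3}^2+\int_0^t\|\nabla\dpt\psi\|_{H^3}^2
\]
dominates $\|\nabla\psi(t)\|_{H^3}^2$, and we arrive at
\[
E(t)\leqslant C\sigma^2+o(1)+C\int_0^tg^2E .
\]
Gr\"onwall's lemma yields $E\leqslant C\sigma^2+o(1)$. For small $\sigma$ and $h$, this improves the assumed bound, which therefore holds on the whole interval of existence within $[0,1]$.

For fixed $h$, it follows that $X-\mathrm{Id}$ is bounded in $H^4$, $\dpt X$ is bounded in $H^3$, and $F^{-1}$ is bounded. Hence $(z-\widetilde z,u)$ is bounded in $H^3$, with $z$ in a compact subset of $\cO$, and the solution is smooth on $[0,\tau]$. Finally,
\[
\|\nabla\chi(\cdot,0)-Z(\cdot,0)\|_{H^1(0,1)}+h|\chi(1,0)|\leqslant C\sigma+o(1).
\]
Since $\sigma$ is arbitrary, the claim follows.

\medskip\noindent\textbf{Step 3: Iteration.}
Let $V=\sum_jV^\tau_{\zeta_j,N_j}$ be one of the fields of the chain, and let $\eta'>0$. Take an even Schwartz function whose Fourier transform is concentrated near the points $\pm N_j$, with mass $(2\pi)^d\zeta_j/2$ at each. Approximate it in the Schwartz class by an even $\vph\in C_c^\infty$. In this way we obtain $\|V_\vph-V\|\leqslant\eta'$ on a fixed neighborhood of the chain. If all $\zeta_j^2$ vanish, we can take $\vph^2=0$.

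Divide the chain into $O(1/\eps)$ steps of length at most $\eps$, each contained in one integral curve. At each step, apply Step 2 to the solution constructed so far, with the corresponding $\vph$, the length of the step as amplitude, and a sufficiently small $h$. By \eqref{expand}, the successive histories follow the Euler scheme for the chain, with an error at most $\eps\eta'+C_\vph\eps^2$ per step. They therefore stay within $C(\eta'+C_\vph\eps)$ of the chain, where $C$ depends only on the chain and its fields. We choose first $\eta'$ and then $\eps$ small.

It remains to estimate the perturbation. Let $\Phi$ be the sum of the bumps already inserted, and let $\Phi^+$ be the sum after one more step. For small $h$, the oscillation of $\Phi$ on the support of the new bump is at most $\eps$. Hence
\[
\|\Phi^+\|_{L^\infty}\leqslant\max\{\|\Phi\|_{L^\infty},\,|\Phi(y_0)|+C_\vph\eps\}.
\]
Now $z_0(y_0)+\Phi(y_0)$ is the first component of the current history, so $|\Phi(y_0)|\leqslant\delta+C(\eta'+C_\vph\eps)$. This gives the $L^\infty$ bound.

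Next, the Littlewood--Paley blocks of $\vph_h=\vph((\cdot-y_0)/h)$ satisfy
\[
2^{jd/2}\|\Delta_j\vph_h\|_{L^2}\leqslant C_\vph\min\{(2^jh)^d,(2^jh)^{-1}\}.
\]
This sequence is bounded in $\ell^m$ and tends to zero termwise as $h\to0$. For small $h$, therefore,
\[
\|\Phi^+\|^m_{B^{d/2}_{2,m}}\leqslant\|\Phi\|^m_{B^{d/2}_{2,m}}+C_\vph\eps^m .
\]
The total is $O(\eps^{m-1})$, which is small because $m>1$. The support, the $L^1$ norm and the change in $X(1,y_0)$ are all controlled by taking each $h$ small. \qed

\subsection{Proof of Lemma \ref{amplify}}
All the fields in this proof leave $z_*$ fixed, and we regard them as fields on $C^1([0,1];\R^{d\times d})$, whose norm is denoted by $\|\cdot\|$. By \eqref{lam}, up to an error $O((\|A\|+\tau)^2)$,
\begin{equation}\label{lin}
b\otimes n=-\frac{2\mu_\zeta}{\mu}DN\otimes N+\Big[2\mu_\zeta\Big(\frac1\mu-\frac1\nu\Big)N\cdot DN-\frac{\lambda_\zeta\theta-\tau P_\zeta}{\nu}\Big]N\otimes N .
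\end{equation}
Here $g_\zeta=\zeta\cdot\nabla g(z_*)$, and $\mu,\nu$ are evaluated at $z_*$. Set $J=e_1\otimes e_1-e_2\otimes e_2$.

\medskip\noindent\textbf{Step 1: The starting point.}
The initial path is $\tau\nabla u_0(y_0)+O(\tau^2)$. We first reach a path
\[
A^0=\tau A_*+O(\tau^2),\qquad\text{with $A_*$ a constant matrix and } q_*:=q(A_*)>0 .
\]
If $\D u_0(y_0)$ is not a multiple of the identity, it suffices to choose the axes. If $\D u_0(y_0)=0$, follow $V^\tau_{\zeta,e_1}-V^\tau_{\zeta,e_2}$, with $\zeta=(1,0)$, for a small fixed time $s_0$. By \eqref{lin} this gives
\[
A_*=\nabla u_0(y_0)+s_0\nu^{-1}\partial_\rho P\,J+O(s_0^2),
\]
and $q_*>0$ since $\partial_\rho P>0$.

\medskip\noindent\textbf{Step 2: Exponential growth.}
Since $\nu>\mu$, we can choose $\zeta$ with $2\mu_\zeta(1/\mu-1/\nu)=1$. We take $\zeta^2=0$ if $\partial_\rho\mu(z_*)\neq0$. With $N_\pm=(e_1\pm e_2)/\sqrt2$, let
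\[
Y^\tau=V^\tau_{\zeta,e_1}+V^\tau_{\zeta,e_2}-V^\tau_{\zeta,N_+}-V^\tau_{\zeta,N_-}.
\]
The corresponding signed sum of the matrices $N\otimes N$ vanishes. Thus \eqref{lin} gives
\[
Y^\tau(A)=\cL A+O\big((\|A\|+\tau)^2\big),\qquad \cL A=\tfrac12qJ-D_{12}(e_1\otimes e_2+e_2\otimes e_1).
\]
The flow $e^{s\cL}$ multiplies $q$ by $e^s$, preserves $\theta$, and is bounded on $\{q=0\}$ for $s\geqslant0$.

Let $A^s$ be the integral curve of $Y^\tau$ from $A^0$, and let $s_\tau=\log(a/(q_*\tau))$. If $a$ is small, Duhamel's formula and a continuity argument show that $A^s$ exists on $[0,s_\tau]$ and satisfies
\[
\|A^s\|\leqslant C\tau e^s,\qquad\|A^s-e^{s\cL}A^0\|\leqslant C\tau^2e^{2s},
\]
with $C$ independent of $a$ and $\tau$. At $s=s_\tau$ we obtain $|q-a|+|\theta|\leqslant C(a^2+\tau)$.

\medskip\noindent\textbf{Step 3: The limit lies in $\cD$.}
Let $A^\perp$ be the matrix $A$ with the entries $A_{11}$ and $A_{22}$ replaced by zero. This projection commutes with $\cL$, and its range is contained in $\{q=0\}$. By \eqref{lam} and symmetry under $x_2\mapsto-x_2$, the field $Y^\tau$ maps $\cD$ into $\cD$.

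The smooth map $(A,\tau)\mapsto(Y^\tau(A)-\cL A)^\perp$ therefore vanishes when $A^\perp=0$, and its differential vanishes at the origin. Hence it is bounded by $C(\|A\|+\tau)\|A^\perp\|$. Since $\int_0^{s_\tau}(\|A^s\|+\tau)\,ds\leqslant C$, Gr\"onwall's lemma gives $\|(A^{s_\tau})^\perp\|\leqslant C\tau$.

The paths $A^{s_\tau}$ are bounded in $C^1$. Along a sequence $\tau_j\to0$ they converge uniformly, and the limit satisfies \eqref{seed}. \qed

\subsection{Proof of Lemma \ref{stretch}}
In case (A) we take $\zeta=(1,0)$. In case (B) we take $\zeta=(0,\pm1)$, with the sign for which $\dot\mu>0$.

\medskip\noindent\textbf{Step 1: Complex directions.}
For $\omega\geqslant0$, let $V_\omega$ be the average of the two laminates $V^0_{\zeta,N}$ with $N=(e_1\pm\sqrt\omega\,e_2)/\sqrt{1+\omega}$. For $A\in\cD$, the corresponding normals are $n=\cos\phi\,e_1\pm\sin\phi\,e_2$, with $\tan^2\phi=\omega e^{2l}$. Set
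\[
\Gamma=\cos2\phi=\frac{1-\omega e^{2l}}{1+\omega e^{2l}} .
\]
Take the upper sign, and let $n^\perp=-\sin\phi\,e_1+\cos\phi\,e_2$. Then $2n\cdot Dn=\theta+q\Gamma$ and $2n^\perp\cdot Dn=-q\sin2\phi$, so \eqref{lam} gives
\[
\nu\,b\cdot n=-(\dot k\theta+\dot\mu q\Gamma),\qquad\mu\,b\cdot n^\perp=\dot\mu q\sin2\phi .
\]
The off-diagonal entries cancel in the average. Thus the second component of $V_\omega$ lies in $\cD$ and is determined by
\begin{equation}\label{Vom}
\alpha'=\frac{\dot k\theta+\dot\mu q\Gamma}{\nu},\qquad\theta(V_\omega)=-\alpha',\qquad q(V_\omega)=-\alpha'\Gamma+\frac{\dot\mu}{\mu}q(\Gamma^2-1).
\end{equation}
The differences $V_\omega-V_0$ leave $z_*$ fixed, and we regard them as fields on $\cD$.

If $q>0$, formulas \eqref{Vom} define a real-analytic function of $\omega\in(-e^{-2l(1)},\infty)$ with values in $\cD$. A continuous linear form that vanishes on $(V_\omega-V_0)(A)$ for all $\omega>0$ must vanish on the whole of this interval. By the Hahn--Banach theorem,
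\begin{equation}\label{span}
(V_\omega-V_0)(A)\in\overline{\operatorname{span}}\{(V_{\omega'}-V_0)(A):\omega'>0\}\qquad\text{for all }\omega>-e^{-2l(1)} .
\end{equation}
For a small $\eta>0$, we now choose $\omega=-e^{-2(l(1)+\eta)}$, so that
\[
\Gamma=\coth\big(l(1)+\eta-l\big).
\]
With $\dot\mu(t)>0$ computed for this $\omega$, define
\[
W(A)=\frac{\eta}{\dot\mu(1)}(V_\omega-V_0)(A).
\]
This is a smooth field on the open set $\{q>0\}\subset\cD$.

Let $\mathcal R$ be the closure in $\cD$ of the set of paths reached from $A_\infty$ by following, finitely many times, finite linear combinations of the fields $V_{\omega'}-V_0$, $\omega'>0$. By continuous dependence, $\mathcal R$ is invariant under the local flow of any such combination $Y$. Hence $\dist(A+hY(A),\mathcal R)=o(h)$ for $A\in\mathcal R$. By \eqref{span}, it follows that
\[
\dist(A+hW(A),\mathcal R)=o(h)\quad\text{as }h\downarrow0,\qquad\text{for all }A\in\mathcal R\text{ with }q>0 .
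\]
The Nagumo--Brezis--Martin theorem \cite{Br,Ma} states that a closed subset of a Banach space is invariant under the forward flow of any locally Lipschitz field satisfying this condition. So the integral curve of $W$ from $A_\infty$ stays in $\mathcal R$. Since \eqref{long} is an open condition in $\cD$, it suffices to show that this curve reaches a path satisfying \eqref{long}.

\medskip\noindent\textbf{Step 2: Bounds for $W$.}
We may decrease $\eps_1$ and assume that $\eps_1 S\leqslant1$ and $\eps_1,\eta\leqslant1$. Consider a path with
\begin{equation}\label{boot}
q>0,\qquad|p|\leqslant\eps_1,\qquad\eta\leqslant l(1)\leqslant S .
\end{equation}
Then $|\log(\rho/\rho_*)|\leqslant1$. Below, $C,c_0,c_1$ are positive constants depending only on $S$, $z_*$ and the laws. Using $l$ as the time variable, we claim that
\begin{equation}\label{mud}
\dot\mu(1)\geqslant C^{-1},\qquad \dot\mu\leqslant C\dot\mu(1),\qquad\dot\mu\geqslant C^{-1}\dot\mu(1)\ \text{ where }l\geqslant l(1)-\eta,\qquad|\dot k|\leqslant C\dot\mu\Gamma .
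\end{equation}
In case (A), $\dot\mu$ is comparable to $\alpha>0$, $|\dot k|\leqslant C\alpha$, and
\[
-C\leqslant\frac{d\log\alpha}{dl}=\frac{\rho}{\nu}\big(p\,\partial_\rho k+\Gamma\,\partial_\rho\mu\big)\leqslant C\Gamma .
\]
The lower bound gives the first two inequalities in \eqref{mud}. The upper bound gives the third, since $\eta\coth\eta\leqslant2$.

In case (B), $\dot\mu$ is a positive constant, $\alpha(0)=0$ and $|d\alpha/dl|\leqslant C(|\alpha|+\Gamma)$. Since $\Gamma\geqslant1$ is increasing in $l$, Gr\"onwall's lemma gives $|\alpha|\leqslant C\Gamma$. This proves \eqref{mud} in both cases.

For $V_0$ we have $\Gamma=1$, so $|\theta(V_0)|+|q(V_0)|\leqslant Cq$. For $V_\omega$, \eqref{Vom} gives
\[
\frac{q(V_\omega)}{q}=\dot\mu\Big(\frac1\mu-\frac1\nu\Big)\Gamma^2-\frac{\dot\mu}{\mu}-\frac{\dot k\,p\,\Gamma}{\nu}.
\]
By \eqref{mud}, the last term is absorbed by the first if $\eps_1$ is small. Set $\varpi=\eta\dot\mu/\dot\mu(1)$, so that $0<\varpi\leqslant C\eta$. We obtain
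\begin{equation}\label{West}
c_0\varpi\Gamma^2-C\eta\leqslant\frac{q(W)}{q}\leqslant\frac C\eta,\qquad\frac{|\theta(W)|}{q}\leqslant C(\varpi\Gamma+\eta).
\end{equation}

\medskip\noindent\textbf{Step 3: The flow of $W$.}
Along an integral curve, and for each fixed $t$, we have $\partial_sp=\theta(W)/q-p\,q(W)/q$. By \eqref{West} and Young's inequality,
\[
\tfrac12\partial_sp^2\leqslant C\varpi|p|\Gamma-c_0\varpi p^2\Gamma^2+C\eta\leqslant C\varpi+C\eta\leqslant C\eta .
\]
Where $l\geqslant l(1)-\eta$, we have $\varpi\geqslant\eta/C$ and $\Gamma\geqslant1/(2\eta)$. Hence, for small $\eta$,
\[
\partial_sl(1)=\int_0^{l(1)}\frac{q(W)}{q}\,dl\geqslant c_0\cdot\frac\eta C\cdot\frac{\eta}{4\eta^2}-C\eta S\geqslant c_1 .
\]
Take $a$ so small that \eqref{seed} implies $q>0$, $|p|\leqslant\eps_1/4$ and $a/2\leqslant l(1)<S$. Then take $\eta\leqslant a/2$ sufficiently small. As long as \eqref{boot} holds, $l(1)$ increases and $s\leqslant S/c_1$, so that
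\[
p^2\leqslant\eps_1^2/16+C\eta S/c_1\leqslant\eps_1^2/4 .
\]
By \eqref{West}, $\log q$ and $W$ also remain bounded. The curve therefore continues until $l(1)=S$, and at that point it satisfies \eqref{long}. \qed

\subsection{Proof of Lemma \ref{separate}}
Choose $\rho^\sharp\in I\setminus\{\rho_*\}$. Take $\zeta=(\pm1,0)$ in case (A) and $\zeta=(0,\pm1)$ in case (B), with the sign for which $\zeta\cdot\nabla\mu(z_*)$ has the sign of $\rho^\sharp-\rho_*$. Write $z^s=z_*+s\zeta=(\rho_*^s,c^s)$. After decreasing $\delta$, we have $z^s\in\cO$ and $|\rho_*^s-\rho_*|<|\rho^\sharp-\rho_*|$ for $0\leqslant s\leqslant\delta$. Consider the equation
\begin{equation}\label{ode0}
\frac{d\rho}{dl}=\rho\,\frac{\mu(\rho,c^s)-\mu(z_*)}{\nu(\rho,c^s)},\qquad\rho|_{l=0}=\rho_*^s .
\end{equation}
For $s\in(0,\delta]$, the right-hand side has the sign of $\rho^\sharp-\rho_*$ on the closed interval between $\rho_*^s$ and $\rho^\sharp$. The solution therefore reaches $\rho^\sharp$ at a finite $l=\ell(s)>0$, which depends continuously on $s$. For $s=0$ the solution is constant, so $\ell(s)\to\infty$ as $s\to0$. Let
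\[
S=\min_{(0,\delta]}\ell=\ell(s_*).
\]
For $0\leqslant s\leqslant s_*$ and $0\leqslant l\leqslant S$, the solutions of \eqref{ode0} stay between $\rho_*$ and $\rho^\sharp$.

Now let $(z_*,A)$ satisfy \eqref{long}. Denote its density by $\bar\rho$, and the corresponding viscosities by $\bar\mu$ and $\bar\nu$. Note that $|\log(\bar\rho/\rho_*)|\leqslant\eps_1(S+\eps_1)$. Using $l$ as the time variable, let $\rho^s$ solve
\begin{equation}\label{ode1}
\frac{d\rho}{dl}=\rho\,\frac{(\mu(\rho,c^s)-\bar\mu)(1-p)-\bar\nu p}{\nu(\rho,c^s)},\qquad\rho|_{l=0}=\rho_*^s .
\end{equation}
This is an $O(\eps_1)$ perturbation of \eqref{ode0}. For small $\eps_1$, its solutions exist on $[0,l(1)]$ for all $s\in[0,s_*]$, and $\rho^{s_*}$ ends in $I$. Also $\rho^0=\bar\rho$. Set
\[
\theta^s=-\dpt\log\rho^s,\qquad A^s=A+(\theta^s-\theta)\,e_1\otimes e_1 .
\]
The history $(z^s,A^s)$ has density $\rho^s$. Since $2A_{22}=q(p-1)$, equation \eqref{ode1} says that
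\[
\nu(\rho^s,c^s)\theta^s-2\mu(\rho^s,c^s)A_{22}=\bar\nu\theta-2\bar\mu A_{22}.
\]
In other words, the traction $\Pi^0e_1$ is independent of $s$. Differentiating in $s$, we obtain \eqref{lam} with $n=N=e_1$ and $\alpha=\partial_s\log\rho^s$. Thus $(z^s,A^s)_{0\leqslant s\leqslant s_*}$ is an integral curve of $V^0_{\zeta,e_1}$, and it is the required chain. \qed

\section{Proof of the main results}\label{sec4}
\subsection{Smooth solutions}
\begin{proof}[Proof of Theorem \ref{th2}]
Choose $y_0\in B$ as in \eqref{nondeg}, and set $z_*=z_0(y_0)$ and $\delta=\eps/2$. Lemma \ref{separate} provides $S$ and $\eps_1$. Take $a$ small enough for Lemmas \ref{amplify} and \ref{stretch}, and let $\tau_j$, $A_j$ and $A_\infty$ be given by Lemma \ref{amplify}. By Lemmas \ref{stretch} and \ref{separate}, a $0$-chain of amplitude at most $\delta$ joins $(z_*,A_\infty)$ to a history with $\rho(1)\in I$.

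This chain consists of finitely many integral curves of smooth fields, which depend smoothly on $\tau$. For large $j$, the same choices of $\zeta$, $N$ and lengths therefore define a $\tau_j$-chain starting from $(z_*,A_j)$. It has the same amplitude and also ends with $\rho(1)\in I$.

Fix such a $j$, large enough that $\tau=\tau_j<T$ and that the unperturbed particle issued from $y_0$ lies in $B$ at time $\tau$. Join this chain to the one from Lemma \ref{amplify}, and apply Lemma \ref{realize} with a small $\eta$. Since $\rho(1)$ is a continuous function of the history, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
Apply Lemma \ref{amplify} to the constant solution $(\widetilde z,0)$. Let $\zeta$ satisfy $\zeta\cdot\nabla\mu(\widetilde z)=1$, with $\zeta^2=0$ if $\partial_\rho\mu(\widetilde z)\neq0$. The derivative of $\log\rho(1)$ along $V^0_{\zeta,e_1}-V^0_{\zeta,e_2}$ at $(\widetilde z,A_\infty)$ equals $\alpha_+(1)-\alpha_-(1)$, where
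\[
\nu\alpha_\pm'=\dot k\theta\pm\dot\mu q,\qquad\alpha_+(0)=\alpha_-(0).
\]
By \eqref{seed}, this derivative is $2a/\nu(\widetilde z)+O(a^2)$. Fix $a$ so small that it is nonzero. Then some $0$-chain of amplitude zero joins $(\widetilde z,A_\infty)$ to a history with $|\rho(1)-\widetilde\rho|=:2\delta_0>0$. The number $\delta_0$ does not depend on $T$ or $\eps$, and we conclude as in the preceding proof.
\end{proof}

\subsection{Weak solutions}
\begin{proof}[Proof of Theorem \ref{th1}]
Fix $T>0$, a ball $B$, an open interval $I\subset(0,\infty)$ and an admissible range $\mathcal Z$. Let $\mathcal E\subset\cU$ be the set of $z_0$ such that every weak solution on $(0,T)$, with data $(z_0,u_0)$ and $z\in\mathcal Z$, satisfies $\rho\in I$ on a subset of $(0,T)\times B$ of positive measure. We claim that the interior of $\mathcal E$ is dense.

Smooth data are dense in $\cU$. By Theorem \ref{th2}, so are the smooth data $\bar z_0$ whose solution exists on some $[0,\tau]\subset[0,T)$ and satisfies $\bar\rho(\tau,x)\in I$ for some $x\in B$. For such data, $\bar\rho$ takes its values in a compact subset of $I$ on a subset $Q\subset(0,\tau)\times B$ of positive measure. If a weak solution had $\rho\notin I$ almost everywhere on $Q$, then $\iint\min\{1,|\rho-\bar\rho|^2\}$ would be bounded below by a positive constant depending only on $\bar\rho$, $Q$ and $I$. Lemma \ref{stable} excludes this for $z_0$ close to $\bar z_0$, which proves the claim.

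Now intersect these interiors over all rational $T$, all balls and intervals with rational parameters, and a countable family of admissible ranges such that every admissible range is contained in one of them. The set $\cU$ is open in a complete metric space, so Baire's theorem gives a dense $G_\delta$ set. Assertion (2) follows at once. For assertion (1), a solution with $\rho$ and $1/\rho$ bounded has a compact range, and we obtain a contradiction by taking $I$ disjoint from the values of $\rho$.

In case (A), Theorem \ref{th2} does not change $c_0$. The same proof therefore applies in $\{c_0\equiv\widetilde c\}$.
\end{proof}

\appendix
\section{Weak--strong stability}\label{app}
We prove Lemma \ref{stable}. Enlarging $\mathcal Z$, we may assume that it is a product of intervals containing the values of $\bar z$. In the conservative variables $w=(\rho,\rho c)$, set
\[
\cH(w)=H(\rho,c)+K\rho(c-\widetilde c)^2,
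\]
where $K$ is a large constant. Then $w\cdot D\cH-\cH=P-\widetilde P$, and both $\cH$ and $D\cH$ vanish at the state at infinity. The integral of $\rho(c-\widetilde c)^2$ is conserved, so the energy inequality holds with $\cH$ in place of $H$. For a function $g$, we write $g(w|\bar w)=g(w)-g(\bar w)-Dg(\bar w)\cdot(w-\bar w)$.

\medskip\noindent\textbf{Step 1: Coercivity.}
Let $\mathfrak e=\cH(w|\bar w)$ and $\kappa(c)=H(\bar\rho,c)/\bar\rho+K(c-\widetilde c)^2$. A direct computation gives
\[
\mathfrak e=\rho\int_{\bar\rho}^\rho\frac{P(s,c)-P(\bar\rho,\bar c)}{s^2}\,ds+\rho\big[\kappa(c)-\kappa(\bar c)-\kappa'(\bar c)(c-\bar c)\big].
\]
For large $K$, the second term is at least $\frac K2\rho|c-\bar c|^2$. Under (G), the first term tends uniformly to $P(\bar\rho,\bar c)>0$ as $\rho\to0$, so it is bounded below by a positive constant when $\rho<\rho_1$, for some $\rho_1>0$. If $\mathcal Z$ is compact, we choose $\rho_1$ so that this region is empty.

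For $\rho\geqslant\rho_1$, the first term equals
\[
G+O\big(|c-\bar c||\rho-\bar\rho|\big),\qquad G=\rho\int_{\bar\rho}^\rho\frac{P(s,c)-P(\bar\rho,c)}{s^2}\,ds .
\]
Since $\partial_\rho P>0$, we have $G\gtrsim|\rho-\bar\rho|^2/\rho$ in this region, and $G\gtrsim\rho+|H|$ for large $\rho$. For large $K$, the cross term is absorbed by Young's inequality. Thus, for a suitable $\rho_2$ and for $z\in\mathcal Z$,
\begin{equation}\label{coer}
\mathfrak e\gtrsim1\ \text{ if }\rho<\rho_1,\qquad\mathfrak e\gtrsim\frac{|w-\bar w|^2}{\rho}\ \text{ if }\rho\geqslant\rho_1,\qquad\mathfrak e\gtrsim\rho+P+\mu+|\lambda|\ \text{ if }\rho>\rho_2 .
\end{equation}
We choose $K$ and $\rho_1$ so that the same bounds hold with $\bar z$ replaced by $\widetilde z$. The energy inequality then bounds the measure of $\Omega=\{\rho<\rho_1\}$, uniformly for $z_0$ near $\bar z_0$.

Let $v=u-\bar u$. Combining $\|v\|_{L^2(\Omega)}\leqslant|\Omega|^{1/4}\|v\|_{L^4}$ with the Gagliardo--Nirenberg and Young inequalities, we get
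\begin{equation}\label{vL2}
\|v\|_{L^2}^2\leqslant C\int\rho|v|^2+C\|\nabla v\|_{L^2}^2 .
\end{equation}

\medskip\noindent\textbf{Step 2: The relative energy inequality.}
Let $E=\int(\frac12\rho|v|^2+\mathfrak e)$. We test the momentum equation with $\bar u$, the mass equation with $|\bar u|^2/2$, and the equations for $w$ with $D\cH(\bar w)$. These functions belong to $C^1([0,\tau];H^\infty)$. They are admissible by a cutoff argument, since $w-\bar w$, $wu$, $\rho u\otimes u$, $P-\widetilde P$ and $\mathbb S$ belong to $L^2(0,\tau;L^1+L^2)$.

We combine the results with the energy inequality, the momentum equation for $\bar u$, and the identities
\[
D^2\cH(\bar w)\bar w=DP(\bar w),\qquad(\dpt+\bar u\cdot\nabla)D\cH(\bar w)=-DP(\bar w)\dvg\bar u .
\]
For almost every $t$, this gives
\begin{align*}
E(t)+\int_0^t\!\!\int\mathbb S(z,\nabla v):\nabla v\leqslant E(0)&+\int_0^t\!\!\int\big(\mathbb S(\bar z,\nabla\bar u)-\mathbb S(z,\nabla\bar u)\big):\nabla v\\
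&-\int_0^t\!\!\int\big(\rho v\cdot(v\cdot\nabla)\bar u+P(w|\bar w)\dvg\bar u\big)\\
&-\int_0^t\!\!\int\big((\rho-\bar\rho)v\cdot(\dpt\bar u+\bar u\cdot\nabla\bar u)+(w-\bar w)\cdot(v\cdot\nabla)D\cH(\bar w)\big).
\end{align*}
By \eqref{coer}, $|P(w|\bar w)|\lesssim\mathfrak e$, so the second line is at most $C\int_0^tE$.

The integrand in the third line is bounded by $C|w-\bar w||v|$. Outside $\Omega$, this is at most $C(\mathfrak e+\rho|v|^2)$. The integral over $\Omega$ is at most $C|\Omega|^{1/2}\|v\|_{L^2}$. Since $|\Omega|\lesssim E$, \eqref{vL2} bounds it by $CE+\sigma\|\nabla v\|_{L^2}^2$, for any $\sigma>0$.

For the first line, write $\mathbb S(z,\nabla v)=2\mu\D^0v+\check\lambda(\dvg v)I$, where $\D^0v$ is the trace-free part of $\D v$ and $\check\lambda=\lambda+2\mu/d\geqslant0$. By \eqref{coer} and the lower bound on $\mu$,
\[
\frac{|\mu(z)-\mu(\bar z)|^2}{\mu(z)}+\frac{|\check\lambda(z)-\check\lambda(\bar z)|^2}{1+\check\lambda(z)}\lesssim\mathfrak e .
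\]
The integrand in the first line is therefore at most $C\mathfrak e+\sigma\big(\mu|\D^0v|^2+(1+\check\lambda)|\dvg v|^2\big)$.

For small $\sigma$, the terms containing $\sigma$ are absorbed into the left-hand side by \eqref{korn}. Gr\"onwall's lemma gives $E(t)\leqslant CE(0)\leqslant C\|z_0-\bar z_0\|_{L^2}^2$. Finally, $\min\{1,|\rho-\bar\rho|^2\}\lesssim\mathfrak e$ by \eqref{coer}, and the lemma follows. \qed

\end{document}
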